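# Hankel transforms and transfer operators for the Kuznetsov formula of $\mathrm{GL}_n$: the adjoint $L$-function and lifting from tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sakellaridis showed that two operations on Kuznetsov orbital integrals for $\mathbb G_m\times \mathrm{SL}_2$ are built from abelian Fourier transforms: the Hankel transform of the symmetric-square $L$-function, and the transfer to a torus. We extend both to $\mathrm{GL}_n$, for every $n$. Over any local field, the Hankel transform of the twisted adjoint $L$-function is an explicit unitary operator, composed of Fourier transforms in $n^2$ variables altogether. It acts on relative characters by gamma factors, and it satisfies the fundamental lemma for the Hecke algebra and a global Poisson summation formula. In characteristic zero, its first half gives the transfer operator for every cyclic automorphic induction. Over $p$-adic fields this yields abelian transfer operators to all maximal tori built from towers of cyclic extensions, with no restriction on ramification.

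## 1. Introduction

The "beyond endoscopy" program asks for functional equations and functorial lifts to appear on the geometric side of a trace formula, through operators to which Poisson summation can be applied. We call an operator *abelian* if it is a finite composition of:

- Fourier transforms on vector spaces and Fourier convolutions on tori;
- rational substitutions;
- multiplications by additive or multiplicative characters of rational functions.

In [S2], Sakellaridis constructed two such operators for the Kuznetsov formula of $\mathbb G_m\times\mathrm{SL}_2$. One is the Hankel transform of the symmetric-square $L$-function [S2, §9]. The other is the transfer to a one-dimensional torus which underlies Venkatesh's thesis [V], [S2, §10]. The symmetric square is the adjoint representation twisted by the identity character of $\mathbb G_m$, so both belong to the case $n=2$ of a theory of the twisted adjoint $L$-function of $\mathrm{GL}_n$. Here we develop that theory for all $n$.

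### 1.1. The Rankin–Selberg variety

Let $G=\mathrm{GL}_n$, with standard representation $V$, and let $\bar X=V\times G$. The generic $\mathrm{SL}_n$-orbits on $\bar X$ are parametrized by a scalar $r$ and a characteristic polynomial $a$. The generic Kuznetsov orbits for $\mathbb G_m\times G$ also depend on $n+1$ parameters. Rankin–Selberg unfolding relates the two quotients by an oscillatory integral in $n(n-1)/2$ variables, which for $n=2$ is a Fourier transform.

The main geometric point of this paper is that consecutive stages of the unfolding always lie over a common torus (Lemma 2.1.1). As a result, the unfolding descends to a unitary operator
$$\bar{\mathcal U}=\mathscr F_{n-1}\circ\cdots\circ\mathscr F_1$$
on functions of $n+1$ variables. Here $\mathscr F_k$ is an ordinary Fourier transform in $n-k$ variables, one for each positive root of height $k$. Between two steps there is a birational change of coordinates, found by solving a linear system (§2.3).

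### 1.2. Functional equation of the adjoint $L$-function

Fourier transform on $V$ descends to the operator
$$\mathcal H_XO(r,a)=\int_{E_a}O\big(D(a)\,\mathrm{Nm}(\tau)/r,\;a\big)\,\psi(\operatorname{tr}\tau)\,|\mathrm{Nm}\,\tau|^{-1/2}\,d\tau,\tag{1.1}$$
where $E_a=F[\lambda]/(a)$ and $D(a)$ is the discriminant. Let $\mathfrak j f(r,g)=f(\epsilon r^{-1},(-1)^{n-1}g)$, with $\epsilon=(-1)^{n(n-1)/2}$. Theorem 4.0.1 says that
$$\mathcal H_{\mathrm{Ad}}=\mathfrak j\circ\mathscr F_{n-1}\cdots\mathscr F_1\circ\mathcal H_X\circ\mathscr F_1^{-1}\cdots\mathscr F_{n-1}^{-1}\tag{1.2}$$
is the Hankel transform of the representation $\mathrm{Id}\otimes\mathfrak{gl}_n$. Removing one abelian gamma factor gives that of $\mathrm{Id}\otimes\mathfrak{sl}_n$ (§4.6), which for $n=2$ is the symmetric square. Section 6 proves a Poisson summation formula for (1.2), under conditions at two places of the kind proposed in [BK]. In [S2], the Poisson formula is left as an expectation.

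### 1.3. Functorial transfer from tori to $\mathrm{GL}_n$

Let $E/F$ be cyclic of degree dividing $n$, with associated character $\eta$. Apply $\bar{\mathcal U}^{-1}$, integrate against $\eta(r)|r|^{1/2}$, and evaluate at the characteristic polynomials of elements of $\mathrm{GL}_m(E)$, where $m=n/[E:F]$. Up to a simple factor, this is the transfer operator for automorphic induction (Theorem 5.1.1). By iteration we reach every torus $\prod E_i^\times$ of a $p$-adic $\mathrm{GL}_n$ whose fields $E_i$ are towers of cyclic extensions of $F$ (Theorem 5.1.2). All Galois extensions are such towers.

### 1.4. Earlier work, and the limits of the method

The strategy is that of [S2]: descend the unfolding and the fibrewise Fourier transform, and then pass through endoscopy. The unfolding comes from [JPSS], and its interpretation by Fourier transforms from [SV, §9.5]. That orbital integrals on $\bar X$ are Tate integrals is the idea of Jacquet and Zagier [JZ]; see [Fl] for $\mathrm{GL}_n$. The first factor $\mathscr F_1$ is the Fourier transform on the Steinberg base used in [FLN]. Lemma 2.1.1 is related to Steinberg's cross-section and to the Brunovský normal form of control theory.

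Jacquet [J1] found the abelian Hankel transform of the standard $L$-function of $\mathrm{GL}_n$. In rank one, Luo and Ngô [LN] computed Fourier kernels on the group, and Deng and Wu [DW] derived the symmetric-square functional equation from a trace formula. Sakellaridis and Wan [SW] have announced a comparison of the Kuznetsov and Arthur–Selberg formulas for $\mathrm{GL}_n$, with explicit operators in low rank. That overlaps with the case $E=F$ of Theorem 5.1.1, for which no priority is claimed.

We do not obtain an abelian formula for the remaining tori, such as those of non-Galois cubic fields, or for groups of other types. Our spaces of test functions are defined as images of $\mathcal S(\bar X)$, and we do not describe their germs. Section 5 uses the endoscopic theory of automorphic induction, just as [S2] uses Labesse–Langlands.

### 1.5. Notation

Let $F$ be a local field, $\psi$ a nontrivial additive character, and $n\ge2$. We identify varieties with their $F$-points. Elements of $V=F^n$ are row vectors, and $V_k=\langle e_1,\dots,e_k\rangle$. The group $N$ consists of the *lower* unitriangular matrices, with $\psi(u)=\psi(\sum u_{i+1,i})$. The standard maximal compact subgroup is $K$.

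The symbol $\mathcal S$ denotes Schwartz–Bruhat functions; in the Archimedean case these decay faster than any power, together with their derivatives. We write $\|\cdot\|$ for the maximum of $1$ and the absolute values of the coordinates. For a point of $G$ or of a torus, the coordinates include those of its inverse. For a scalar, $\langle x\rangle=\max(1,|x|)$.

We use the self-dual measure on $F$, the product measure on unipotent groups, and $|\det g|^{-m}\prod dg_{ij}$ on $\mathrm{GL}_m$. The fibre $G^r=\{\det=r\}$ carries the quotient of $dg$ by $d^\times r$. For a function $f$ on $F^\times\times G$ and a character $\chi$, with $|\chi|=|\cdot|^{\operatorname{Re}\chi}$, put
$$M_\chi f=\int f(r,\cdot)\chi(r)\,d^\times r,\qquad f^\vee(r,g)=f(r^{-1},g).$$
For $g$ in the big Bruhat cell, put
$$\mathrm{Kl}(\varphi)(g)=\int_{N\times N}\varphi(ugu')\psi(uu')\,du\,du'.$$
The standard test functions for the Kuznetsov formula of $G$ form the space $\mathcal K_G=\mathrm{Kl}(\mathcal S(G))$. Those for $\mathbb G_m\times G$ form $\mathcal D=\mathrm{Kl}(\mathcal S(F^\times\times G))$.

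## 2. Cross-sections and Fourier transforms

This section contains the linear algebra behind the operator $\bar{\mathcal U}$.

### 2.1. Cross-sections

Let $N_k\subset N$ consist of the matrices whose off-diagonal entries lie in the first $k$ columns. Let $L_k=\mathrm{GL}_{n-k}$ be the lower right block, and put $P_k=L_kN_k$. Thus $P_1$ is the stabilizer of $e_1$, and $P_n=N_n=N_{n-1}=N$.

For $x=(x_{k+1},\dots,x_n)$, let $u_k(x)$ have the entries $x_i$ below the diagonal in column $k$, and no other off-diagonal entries. These matrices form a group $U_k$, and $N_k=U_k\ltimes N_{k-1}$. For $t\in\mathbb G_m^k$, define a monomial matrix $z_k(t)$ by
$$e_i\,z_k(t)=e_{i+k}\quad(i\le n-k),\qquad e_{n+1-j}\,z_k(t)=t_je_j\quad(j\le k).$$

**2.1.1. Lemma.** *For $1\le k\le n$, the map*
$$P_k\times\mathbb G_m^k\times N_k\to G,\qquad(p,t,u)\mapsto p\,z_k(t)\,u\,p^{-1}$$
*is an isomorphism onto an open subvariety $\Omega_k$.*

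*Proof.* Both sides are smooth of dimension $n^2$. A monomorphism between them is étale, hence an open immersion. It is therefore enough to prove injectivity on points in any $F$-algebra.

Two preimages of one point give an equation $qz=z'q'$. Here $z=z_k(t)$ and $z'=z_k(t')$, and $q,q'\in P_k$ have the same last $n-k$ columns. We must show that $q=q'=1$ and $t=t'$.

For $i\le k$, the $i$-th rows of $q$ and $q'$ lie in $e_i+V_{i-1}$. If this holds for some $i\le n-k$, then
$$e_{i+k}q'=e_iqz\in e_{i+k}+V_{i+k-1},$$
so it holds for $i+k$. Thus $q,q'\in N$.

Let $w$ be the permutation underlying $z$. Since $q'=z'^{-1}qz$, the entry $q'_{w(i)w(j)}$ is a unit times $q_{ij}$, and the diagonal entries give $t=t'$. Suppose that $q_{ij}\ne0$ with $i>j$ and $i$ maximal. Then $w(i)>w(j)$, which forces $i\le n-k$. But then $q_{i+k,j+k}=q'_{i+k,j+k}\ne0$, a contradiction. ∎

The set $\Omega_n$ is the big cell. For $k=1$, the matrix $\gamma_a=z_1(t)u_1(x)$ is the companion matrix of
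$$a=\lambda^n-x_2\lambda^{n-1}-\dots-x_n\lambda-t.$$
The vectors $e_1,e_1\gamma_a,\dots,e_1\gamma_a^{n-1}$ have determinant $1$.

**2.1.2. Lemma.** *For $(h,t,u)\in G\times\mathbb G_m^k\times N_k$, put $y=h^{-1}z_k(t)uh$, and let $v\in V^k$ consist of the first $k$ rows of any element of $P_kh$. There is a monomial*
$$C=(\det h)^{m_0}t_1^{m_1}\cdots t_k^{m_k},\qquad m_0>0,$$
*which is a polynomial in $(v,y,y^{-1})$, and such that all coordinates of $h,t,u$ are polynomials in $(v,y,y^{-1},C^{-1})$.*

*Proof.* The open set $\Omega_k$ is affine and $F[G]$ is factorial, so $\Omega_k=\{c\ne0\}$ for some $c\in F[G]$. Its complement is stable under the connected group $P_k\ltimes N_k$. Hence $c(pgup^{-1})=(\det p)^{-m_0}c(g)$ for some integer $m_0$.

The function $C(h,y)=(\det h)^{m_0}c(hyh^{-1})$ on $G\times G$ is left $P_k$-invariant in $h$. At the points considered it equals $(\det h)^{m_0}c(z_k(t))$. This is a monomial after rescaling $c$, because $c(z_k(t))$ is a unit on a torus.

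By Lemma 2.1.1, the coordinates of $h,t,u$ are $P_k$-invariant regular functions on $\{C\neq0\}\subset G\times G$. They become regular on $G\times G$ after multiplication by a power of $C$.

Let $k<n$. A $P_k$-invariant regular function on $G$ depends only on the first $k$ rows. It is polynomial in them, since the linearly dependent $k$-tuples have codimension at least two. In particular, $C$ is a homogeneous polynomial of degree $nm_0$ in $v$, so $m_0\geq 0$. If $m_0=0$, then $\Omega_k$ is stable under conjugation. This is impossible: no element of $\Omega_k$ preserves $V_k$, whereas over $\bar F$ every matrix has a conjugate which does.

For $k=n$ the integer $m_0$ is arbitrary. We take it so large that $C/\det h$ is polynomial in $h$. ∎

### 2.2. Half-densities

For $0\le k\le n-1$, consider measurable functions on $F^\times\times G$ satisfying
$$O(r\det p,\;pgup^{-1})=|\det p|^{k+\frac12}\psi(u)^{-1}O(r,g),\qquad p\in P_{k+1},\ u\in N_k.\tag{2.1}$$
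By Lemma 2.1.1 with index $k+1$, such a function is determined almost everywhere by
$$O^+(r,t,x)=O\big(r,\;z_{k+1}(t)u_{k+1}(x)\big).$$
If $k\geq1$, the same lemma with index $k$ shows that it is also determined by
$$O^-(r,t,\xi)=|\det l|^{-k-\frac12}\,O\big(r\det l,\;l\,z_k(t)\,l^{-1}\big).$$
Here $\xi=(\xi_{k+1},\dots,\xi_n)\ne0$, and $l\in L_k$ is any element with $e_{k+1}l=\xi$. Either of $O^\pm$ may be prescribed arbitrarily.

Define $\nu_k$ by $dg=\nu_k(t)\,dl\,du\,du'\,d^\times t$ in the coordinates $g=luz_k(t)u'l^{-1}$. We claim that, for $k\ge1$,
$$\int|O^+|^2\,\nu_{k+1}(t)\,d^\times r\,d^\times t\,dx=\int|O^-|^2\,\nu_k(t)\,d^\times r\,d^\times t\,d\xi.\tag{2.2}$$
Both sides are the total mass of the quotient of $|O|^2d^\times r\,dg$ by the right Haar measure $|\det p|^{2k+1}d_{\rm left}p\,du$ of $P_{k+1}\ltimes N_k$. For $O^+$ this is immediate from (2.1). For $O^-$, write an element of $L_k$ as $pl$, with $p\in P_{k+1}\cap L_k$ and $l$ depending on $\xi$. The Haar measure of $L_k$ becomes $|\det l|^{-1}d_{\rm left}p\,d\xi$, and conjugating $u,u'$ by $l$ contributes $|\det l|^{-2k}$. These factors cancel the $|\det l|^{2k+1}$ in $|O|^2$.

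Let $L^2_k$ be the Hilbert space with squared norm the left side of (2.2). Then $L^2_0$ consists of functions of $(r,a)$, and $L^2_{n-1}$ is the space of square-integrable half-densities for the Kuznetsov formula. By (2.2),
$$(\mathscr F_kO)^-(r,t,\xi)=\int_{F^{n-k}}O^+(r,t,x)\,\psi(\xi\cdot x)\,dx$$
defines a unitary isomorphism $\mathscr F_k:L^2_{k-1}\to L^2_k$. We put $\bar{\mathcal U}=\mathscr F_{n-1}\cdots\mathscr F_1$.

### 2.3. The changes of coordinates

To compose these operators one passes from $O^-$ to $O^+$. Let $(t,\xi)$ be generic and put $z=z_k(t)$. Write $(e'_1,\dots,e'_{k+1})=(e_1,\dots,e_k,\xi)$ and $V'_j=\langle e_1',\dots,e'_j\rangle$. Consider the following linear system for the rows of a matrix $b$:
$$b_j\in e'_j+V'_{j-1},\quad b_{n+1-j}z\in V'_j\quad(j\le k+1),\qquad b_iz-b_{i+k+1}\in V'_{k+1}\quad(i< n-k).$$
For invertible $b$, it says that $b\in P_{k+1}l$ and that $bzb^{-1}=z_{k+1}(t')u$ with $u\in N_{k+1}$. By Lemma 2.1.1 it has exactly one invertible solution, and hence exactly one solution.

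Put $\rho=\det b$, $x_i=u_{i,k+1}$ and $\vartheta=\sum_{i\le k}u_{i+1,i}$. Then (2.1) gives
$$O^+(r\rho,t',x)=|\rho|^{k+\frac12}\,\psi(\vartheta)\,O^-(r,t,\xi).\tag{2.3}$$
The map $(t,\xi)\mapsto(t',x)$ is birational, since both sides parametrize the same generic orbits.

For $k=n-1$ one finds $\rho=\xi$, $\vartheta=0$ and $t'=(\xi t_1,t_2,\dots,t_{n-1},\xi^{-1})$. The first new case is $n=3$, $k=1$. For $\xi=(\alpha,\beta)$ it gives
$$\rho=-\beta,\qquad t'=\Big(-\frac{\beta t}{\alpha},\frac\alpha\beta\Big),\qquad x=\frac1\alpha,\qquad\vartheta=\frac{t\beta^2}{\alpha}-\frac{\alpha^2}{\beta}.$$

## 3. The Rankin–Selberg variety

### 3.1. Orbital integrals

The group $G$ acts on $\bar X=V\times G$ by $(v,y)h=(vh,h^{-1}yh)$. For $\Phi\in\mathcal S(\bar X)$, let $h\Phi$ be the translate $\Phi(\,\cdot\,h)$, and put
$$\Phi_0(h,g)=\Phi(e_1h,h^{-1}gh),\qquad O_0\Phi(r,g)=|r|^{1/2}\int_{G^r}\Phi_0(h,g)\,dh.$$
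The integral converges for $g\in\Omega_1$, by Lemma 2.1.2, and it satisfies (2.1) with $k=0$.

**3.1.1. Lemma.** *We have $O_0\Phi\in L^2_0$.*

*Proof.* In the coordinates $(v,y)=(e_1,\gamma_a)h$, the measure $dv\,dy$ is $|\det h|\,\nu_1(t)\,dh\,d^\times t\,dx$. Hence
$$\|O_0\Phi\|^2\le\int_{\mathrm{SL}_n}\int_{\bar X}|h\Phi|\,|\Phi|\;dv\,dy\,dh.$$
Bound $|\Phi|$ by a multiple of $\|v\|^{-M}\|y\|^{-M}$, with $M$ large. For $h\in K\,\mathrm{diag}(s_i)\,K$, the integral over $v$ is $\ll\prod\langle s_i\rangle^{-1}\ll\|h\|^{-\varepsilon}$, for some $\varepsilon>0$. The integral over $y$ is $\ll\Xi(h)^2$ by [CHH], because $L^2(G)$ is tempered under $G\times G$. Here $\Xi$ is Harish-Chandra's function, and $\Xi(h)^2\|h\|^{-\varepsilon}$ is integrable on $\mathrm{SL}_n$. ∎

Suppose that $D(a)\ne0$. Identify $E_a=F[\gamma_a]$ with $V$ by $\tau\mapsto e_1\tau$, and give $E_a^\times$ the measure $d^\times\tau=dv/|\mathrm{Nm}\,\tau|$. Then
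$$M_\chi O_0\Phi(a)=\int_{E_a^\times\backslash G}\Big[\int_{E_a^\times}h\Phi(e_1\tau,\gamma_a)\,\chi(\mathrm{Nm}\,\tau)|\mathrm{Nm}\,\tau|^{\frac12}d^\times\tau\Big]\chi(\det h)|\det h|^{\frac12}dh.\tag{3.1}$$
This converges absolutely for $\operatorname{Re}\chi>-\frac12$: the inner integral is a Tate integral, and the conjugacy class of $\gamma_a$ is closed.

### 3.2. Hankel transform for the Rankin–Selberg variety

Put
$$\hat\Phi(v,y)=\int_V\Phi(v',y^{\mathsf t})\,\psi(v\cdot v')\,dv',$$
so that $\widehat{h\Phi}=|\det h|^{-1}\,h^{-\mathsf t}\hat\Phi$. We understand the Fourier convolution (1.1), with $d\tau$ self-dual for $\psi\circ\operatorname{tr}$, as the unitary operator on $L_0^2$ given for unitary $\chi$ by
$$M_{\chi^{-1}}\mathcal H_XO(a)=\chi(D(a))^{-1}\,\gamma_{E_a}(\tfrac12,\chi\circ\mathrm{Nm},\psi\circ\operatorname{tr})\,M_\chi O(a).\tag{3.2}$$

**3.2.1. Proposition.** *We have $O_0\hat\Phi=\mathcal H_XO_0\Phi$.*

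*Proof.* Let $S$ be the Gram matrix of the form $(e_1\tau,e_1\tau')\mapsto\operatorname{tr}(\tau\tau'/a'(\gamma_a))$ on $V$. Then $\gamma_aS=S\gamma_a^{\mathsf t}$. By Euler's formula, $\operatorname{tr}(\gamma_a^i/a'(\gamma_a))$ equals $0$ for $i<n-1$ and $1$ for $i=n-1$. Therefore $\det S=\epsilon$.

Write $M_{\chi^{-1}}O_0\hat\Phi(a)$ as an integral over $G$, and parametrize $G$ by $\tau Sh^{-\mathsf t}$, with $\tau\in E_a^\times$ and $h\in E_a^\times\backslash G$. We obtain $\chi(\epsilon)$ times the expression (3.1), with its bracket replaced by
$$\int_{E_a^\times}\widehat{h\Phi}(e_1\tau S,\gamma_a^{\mathsf t})\,\chi^{-1}(\mathrm{Nm}\,\tau)\,|\mathrm{Nm}\,\tau|^{\frac12}\,d^\times\tau.$$
The first factor is the self-dual Fourier transform of $\tau\mapsto h\Phi(e_1\tau,\gamma_a)$ for the character $\psi(\operatorname{tr}(\,\cdot\,/a'(\gamma_a)))$. By Tate's functional equation, the bracket has been multiplied by
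$$\chi(\mathrm{Nm}\,a'(\gamma_a))^{-1}\,\gamma_{E_a}(\tfrac12,\chi\circ\mathrm{Nm},\psi\circ\operatorname{tr}).$$
Since $\mathrm{Nm}\,a'(\gamma_a)=\epsilon D(a)$, this proves (3.2). ∎

## 4. Hankel transform for the adjoint $L$-function

Define $\mathcal D^-=\bar{\mathcal U}\,O_0\,\mathcal S(\bar X)$. For an irreducible generic representation $\pi$ of $G$, let $J_\pi$ be its relative character (Bessel distribution), normalized as in §4.4. We shall see that it is a functional on $\mathcal K_G$.

**4.0.1. Theorem.** *Let $F$ be any local field and $n\ge2$. The operator $\mathcal H_{\rm Ad}$ of (1.2) is unitary on $L^2_{n-1}$, and has the following properties.*

1. *The space $\mathcal D^-$ contains $\mathcal D$, and $\mathcal H_{\rm Ad}$ maps it isomorphically onto $(\mathcal D^-)^\vee$. On $\mathcal D^-$, each factor $\mathscr F_k^{\pm1}$ is applied to a Schwartz function on every fibre.*

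2. *If $f\in\mathcal D^-$, then $f(r,\cdot)\in\mathcal K_G$ for every $r$. The integral*
$$J_{\chi,\pi}(f)=\int J_\pi(f(r,\cdot))\,\chi(r)\,d^\times r$$
*converges for $\operatorname{Re}\chi\gg0$ and continues meromorphically; on $(\mathcal D^-)^\vee$ it converges for $\operatorname{Re}\chi\ll0$. We have*
$$J_{\chi,\pi}(\mathcal H_{\rm Ad}f)=\gamma\big(\tfrac12,(\pi\otimes\chi)\times\tilde\pi,\psi\big)\,J_{\chi,\pi}(f).$$

3. *Let $F$ be non-Archimedean and $\psi$ of conductor $\mathfrak o$. Let $\varphi_i$ be the spherical function with Satake transform $\operatorname{tr}\mathrm{Sym}^i\mathfrak{gl}_n$, and put $\varphi_i=0$ for $i<0$. For every $\varphi$ in the spherical Hecke algebra, the function*
$$f_\varphi(r,\cdot)=\frac{\operatorname{vol}K}{\operatorname{vol}\mathfrak o^\times}\,|r|^{1/2}\,\mathrm{Kl}(\varphi*\varphi_{\operatorname{val}r})$$
*belongs to $\mathcal D^-$, and $\mathcal H_{\rm Ad}f_\varphi=f_\varphi^\vee$.*

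The proof occupies §§4.1–4.5. Unitarity holds factor by factor.

### 4.1. Unfolding

For $0\le k\le n-1$, put
$$\Phi_k(h,g)=\int_{N_k}\Phi_0(h,gu)\psi(u)\,du,\qquad O_k\Phi(r,g)=|r|^{1/2}\int_{G^r}\Phi_k(h,g)\,dh.$$
The first integral always converges. The second satisfies (2.1) wherever it converges. For $l\in L_k$ and $\xi=e_{k+1}l$, a change of variables gives
$$\Phi_k(lh,lgl^{-1})=|\det l|^k\int\Phi_{k-1}(h,gu_k(x))\,\psi(\xi\cdot x)\,dx.\tag{4.1}$$

**4.1.1. Lemma.** *Let $1\le k\le n$, and let $C$ be as in Lemma 2.1.2. For every $M$ there is a $B$ such that, for every $M'$,*
$$|\Phi_{k-1}(h,z_k(t)u_k(x))|\ll\|(h,t,x)\|^{-M}\,\langle C^{-1}\rangle^{B}\,\langle C\rangle^{-M'}.$$
*In the Archimedean case the same holds for all derivatives in $x$. In the non-Archimedean case the function is locally constant, and it has compact support when $(\det h,t)$ is confined to a compact set.*

*Proof.* Write $h=bs\kappa$, with $b\in N$, $s=\mathrm{diag}(s_i)$ and $\kappa\in K$. Let $v$ consist of the first $k$ rows of $s\kappa$. The integrand of $\Phi_{k-1}(h,g)$ is $\Phi(s_1e_1\kappa,y)\psi(u)$, where $y=h^{-1}guh$.

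Let $i<k$, and let $Y$ be the elementary matrix in position $(i+1,i)$. Multiply $u$ on the right by $b(1+cY)b^{-1}\in N_{k-1}$, where $c\in F$. This multiplies $\psi(u)$ by $\psi(c)$, and translates $y$ on the right by $\kappa^{-1}(1+c\,s_is_{i+1}^{-1}Y)\kappa$.

In the non-Archimedean case, the integral therefore vanishes unless $|s_{i+1}/s_i|$ is bounded. In the Archimedean case, repeated differentiation in $c$ gains any power of $s_i/s_{i+1}$, at the cost of replacing $\Phi$ by derivatives from a bounded set. Combining this with the decay in $s_1$, we obtain, for every $g$ and every $M_0$,
$$|\Phi_{k-1}(h,g)|\ll_{M_0}\int_{N_{k-1}}(\|v\|\,\|y\|)^{-M_0}\,du.\tag{4.2}$$
In the non-Archimedean case, $\|v\|$ and $\|y\|$ may even be taken to be bounded.

Now let $g=z_k(t)u_k(x)$. By Lemma 2.1.2, there is a $B_0$ with
$$\|(h,t,x,u)\|\ll\big(\|v\|\,\|y\|\,\langle C^{-1}\rangle\big)^{B_0},\qquad\langle C\rangle\ll(\|v\|\,\|y\|)^{B_0}.$$
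These inequalities and (4.2) give the estimate and the statement on supports.

For derivatives, move $u_k(x)$ to the right of $u$, which changes neither $du$ nor $\psi(u)$. A derivative in $x$ is then a combination of right derivatives of $\Phi$, with coefficients polynomial in $h^{\pm1}$. ∎

**4.1.2. Proposition.** *For $1\le k\le n-1$ and every $(r,t)$, the function $(O_{k-1}\Phi)^+(r,t,\cdot)$ is Schwartz, and its Fourier transform is $(O_k\Phi)^-(r,t,\cdot)$. Consequently*
$$O_{n-1}\Phi=\bar{\mathcal U}O_0\Phi,\qquad\mathcal H_{\rm Ad}\,O_{n-1}\Phi=\mathfrak j\,O_{n-1}\hat\Phi.\tag{4.3}$$

*Proof.* Lemma 4.1.1 gives the Schwartz property. It also allows us to integrate (4.1), at $g=z_k(t)$, over $h\in G^r$ and to interchange the integrals. Now apply Lemma 3.1.1 and Proposition 3.2.1. ∎

By the case $k=n$ of the lemma, elements of $\mathcal D^-$ are continuous on $F^\times\times\Omega_n$. The space $\mathcal D^-$ is stable under central translations of $g$. It is also stable under translations of $r$, since
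$$O_{n-1}(h\Phi)(r,g)=|\det h|^{-1/2}\,O_{n-1}\Phi(r\det h,g).\tag{4.4}$$
Thus (4.3) gives $\mathcal H_{\rm Ad}\mathcal D^-=(\mathcal D^-)^\vee$.

### 4.2. Standard test functions

For $\Psi\in\mathcal S(G\times G)$, put
$$I_k\Psi(h,g)=\int_{P_{k+1}}\int_{N_k}\Psi(ph,pgup^{-1})\,\psi(u)\,du\,d_{\rm right}p.$$

**4.2.1. Lemma.** *For every $\Psi$ there is a $\Phi\in\mathcal S(\bar X)$ with $\Phi_{n-1}=I_{n-1}\Psi$ and*
$$\Phi(0,\cdot)=0,\qquad\int\Phi_{k-1}(h,gu_k(x))\,dx=0\quad(1\le k\le n-1).\tag{4.5}$$

*Proof.* Every $I_0\Psi$ equals $\Phi_0$ for a Schwartz function $\Phi$ on $(V\smallsetminus0)\times G$, extended by zero. By descending induction, it suffices to construct from $\Psi$ a function $\Psi'$ with the following property: the integral of $I_{k-1}\Psi'(h,gu_k(x))$ against $\psi(x_{k+1})\,dx$ is $I_k\Psi(h,g)$, and its integral against $dx$ is zero.

The map $p\mapsto\xi=e_{k+1}p^{-1}\bmod V_k$ identifies $P_k/P_{k+1}$ with $F^{n-k}\smallsetminus0$. Choose a smooth local section $\xi\mapsto\ell_\xi\in L_k$. On the elements $\ell_\xi p_1$, right Haar measure has the form $\mu(\xi)\,d\xi\,d_{\rm right}p_1$. Choose a test function $\beta$, compactly supported in the domain of the section, with $\int\beta\mu=1$.

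Define $\Psi'$ by prescribing its Fourier transform along the cosets of $U_k$:
$$\int\Psi'(h,gu_k(x))\psi(\xi\cdot x)\,dx=\beta(\xi)\int\Psi\big(\ell_\xi^{-1}h,\;\ell_\xi^{-1}gu_k(x)\ell_\xi\big)\psi(\xi\cdot x)\,dx.$$
The bundle $G\to G/U_k$ is Zariski locally trivial, so a partition of unity and Fourier inversion show that $\Psi'$ is Schwartz. The integral against $dx$ vanishes because $\beta(0)=0$. The other integral is
$$\int_{P_k}\int_{N_k}\Psi'(ph,pgup^{-1})\,\psi(u)\,du\,d_{\rm right}p.$$
The character $pup^{-1}\mapsto\psi(u)$ restricts to $\psi(\xi\cdot x)$ on $U_k$. Hence the inner integral vanishes unless $p=\ell_\xi p_1$, in which case it equals $\beta(\xi)\int_{N_k}\Psi(p_1h,p_1gup_1^{-1})\psi(u)\,du$. Integration over $\xi$ and $p_1$ gives $I_k\Psi$. ∎

For this $\Phi$ we have
$$O_{n-1}\Phi(r,\cdot)=|r|^{1/2}\,\mathrm{Kl}\Big(\int_{G^r}\Psi(h,\cdot)\,dh\Big).\tag{4.6}$$
So $\mathcal D\subset\mathcal D^-$, and part (1) of the theorem is proved.

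### 4.3. Descent to $\mathbb G_m$-coinvariants

Let $\mathcal U_\chi$ be the same succession of Fourier transforms and substitutions as $\bar{\mathcal U}$, with the variable $r$ omitted and the right side of (2.3) multiplied by $\chi(\rho)$.

**4.3.1. Proposition.** *Let $\operatorname{Re}\chi>0$. The integrals $M_\chi O_k\Phi$ converge absolutely almost everywhere, and*
$$M_\chi O_{n-1}\Phi=\mathcal U_\chi M_\chi O_0\Phi.$$
*Each Fourier transform here is applied to a function which is square-integrable on almost every fibre. In particular, $\mathcal U_\chi$ can be inverted factor by factor.*

*Proof.* For almost every $t$,
$$\int\|(O_{k-1}\Phi)^+(r,t,\cdot)\|_{L^2}\,|\chi(r)|\,d^\times r<\infty.$$
For $|r|\le1$ this follows from Cauchy–Schwarz, since $O_{k-1}\Phi\in L^2_{k-1}$. For $|r|\ge1$ it follows from Lemma 4.1.1, since $m_0>0$. Thus $M_\chi$ is a convergent $L^2$-valued integral, and it commutes with the Fourier transform in $x$. Applying $M_\chi$ to (2.3) produces the factor $\chi(\rho)$. ∎

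### 4.4. Relative characters

Let $\pi$ be tempered, realized in its $\psi$-Whittaker model. The inner product $\int_{N\backslash P_1}W\,\overline{W'}\,d_{\rm right}p$ is $G$-invariant [Be, Ba]. We normalize the measure by $|\det h|\,dh=d_{\rm right}p\,dv$, where $v=e_1h$. Put
$$J_\pi(\varphi)=\sum_W(\pi(\varphi)W)(1)\,\overline{W(1)},$$
the sum being over an orthonormal basis. For other generic $\pi$, use dual bases for any nonzero invariant pairing. Define
$$Z(\Phi,\chi,\pi)=\int_{N\backslash G}J_\pi(\Phi_0(h,\cdot))\,\chi(\det h)\,|\det h|^{1/2}\,dh.$$

For $\Phi=\Phi_V\otimes\varphi$, we have
$$J_\pi(\Phi_0(h,\cdot))=\Phi_V(e_1h)\sum_W(\pi(\varphi)W)(h)\,\overline{W(h)}.$$
So $Z$ is a sum of values at $s=\frac12$ of the Rankin–Selberg integrals
$$\mathcal Z(s,W_1,W_2,\Phi_V)=\int_{N\backslash G}W_1(h)W_2(h)\Phi_V(e_1h)|\det h|^s\,dh$$
for $\pi_1=\pi\otimes\chi$ and $\pi_2=\tilde\pi$.

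We use the following facts from [JPSS, J2]. These integrals converge for $\operatorname{Re}s\gg0$, and for $\operatorname{Re}s>0$ when the $\pi_i$ are tempered. They continue meromorphically and satisfy
$$\mathcal Z(1-s,\widetilde W_1,\widetilde W_2,\hat\Phi_V)=\omega_{\pi_2}(-1)^{n-1}\,\gamma(s,\pi_1\times\pi_2,\psi)\,\mathcal Z(s,W_1,W_2,\Phi_V).\tag{4.7}$$
Here $\widetilde W(h)=W(w_0h^{-\mathsf t})$, and $w_0$ is the antidiagonal permutation matrix. In the Archimedean case these statements extend continuously to completed tensor products. As $\pi(\varphi)\in\pi\hat\otimes\tilde\pi$, they apply to $Z(\Phi,\chi,\pi)$ for all $\Phi$.

Suppose that $\pi$ is tempered and $\pi\simeq\pi\otimes\eta$. Let $A_\pi$ be multiplication by $\eta\circ\det$ on the Whittaker model. Integrating first over $N\backslash P_1$, and using the invariance of the inner product, we get
$$Z(\Phi,\eta|\cdot|^{1/2},\pi)=\operatorname{tr}\big(A_\pi\pi(\Phi^\flat)\big),\qquad\Phi^\flat=\int_V\Phi(v,\cdot)\,dv.\tag{4.8}$$
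There is a geometric counterpart. If $\eta\circ\mathrm{Nm}$ is trivial on $E_a^\times$, then (3.1) gives
$$M_{\eta|\cdot|^{1/2}}O_0\Phi(a)=\int_{E_a^\times\backslash G}\Phi^\flat(h^{-1}\gamma_ah)\,\eta(\det h)\,dh.\tag{4.9}$$

Density statements of the following kind go back to Jacquet. The identities just obtained give a short proof over all local fields.

**4.4.1. Lemma.** *For $\varphi\in\mathcal S(G)$, we have $\mathrm{Kl}(\varphi)=0$ if and only if $J_\pi(\varphi)=0$ for all tempered $\pi$.*

*Proof.* Apply Lemma 4.2.1 to $\Psi=\alpha\otimes\varphi$, where $\alpha\in C_c^\infty(G)$ and $\int\alpha(h)|\det h|\,dh=1$. The distribution $J_\pi$ is invariant under $N$-conjugation, and it factors through integration against $\psi$ over right $N$-cosets. Therefore
$$J_\pi(\Phi_0(h,\cdot))=J_\pi(\varphi)\int_N\alpha(uh)\,du,$$
and (4.8) gives $J_\pi(\varphi)=\operatorname{tr}\pi(\Phi^\flat)$.

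By (4.6), $\mathrm{Kl}(\varphi)=M_{|\cdot|^{1/2}}O_{n-1}\Phi$. By Proposition 4.3.1 and (4.9), this vanishes exactly when the regular semisimple orbital integrals of $\Phi^\flat$ vanish. That in turn is equivalent to the vanishing of all tempered traces of $\Phi^\flat$, by the local integrability and the density of characters (Harish-Chandra; [Le], [Ka]). ∎

Every generic $\pi$ is induced from an essentially square-integrable representation, and Jacquet integrals are entire in the inducing parameter. By analytic continuation, $J_\pi$ therefore factors through $\mathcal K_G$ for every generic $\pi$.

The anti-involution $g\mapsto w_0g^{\mathsf t}w_0$ preserves $(N,\psi)$ and fixes the antidiagonal matrices. It thus preserves $\mathrm{Kl}(\varphi)$, and hence $J_\pi$.

*Proof of Theorem 4.0.1(2).* Let $f=O_{n-1}\Phi$. Integrating first over $N$ gives
$$f(r,\cdot)=|r|^{1/2}\int_{N\backslash G^r}\mathrm{Kl}(\Phi_0(h,\cdot))\,dh.$$
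We claim that this integral converges in $\mathcal K_G$, with its quotient topology. Take $h=s\kappa$, and use the translations from the proof of Lemma 4.1.1. In the non-Archimedean case the integrand vanishes unless all $|s_i|$ are bounded, so it has compact support on $N\backslash G^r$. In the Archimedean case each of its seminorms is $\ll\|s\|^B\max_i\langle s_i\rangle^{-M}$ for every $M$, with $B$ independent of $M$. This suffices, since $|\det s|$ is fixed.

Hence $f(r,\cdot)\in\mathcal K_G$ and $J_{\chi,\pi}(f)=Z(\Phi,\chi,\pi)$.

By continuity we may now take $\Phi=\Phi_V\otimes\varphi$. The invariance of $J_\pi$ under the anti-involution gives
$$J_\pi(\hat\Phi_0(h,\cdot))=\hat\Phi_V(e_1h)\sum_W(\pi(\varphi)W)(w_0h^{-\mathsf t})\,\overline{W(w_0h^{-\mathsf t})}.$$
Since $\det w_0=\epsilon$, equation (4.7) yields
$$Z(\hat\Phi,\chi^{-1},\pi)=\chi(\epsilon)\,\omega_\pi(-1)^{n-1}\,\gamma\big(\tfrac12,(\pi\otimes\chi)\times\tilde\pi,\psi\big)\,Z(\Phi,\chi,\pi).$$
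The two signs are cancelled by those in the definition of $\mathfrak j$, and (4.3) concludes the proof. ∎

### 4.5. Basic vector

Take $\Phi=1_{\mathfrak o^n}\otimes\varphi$, with $\varphi$ spherical. Then $Z(\Phi,\chi,\pi)$ vanishes unless $\chi$ and $\pi$ are unramified. Let $\pi$ be unramified and tempered, with spherical Whittaker function $W$ normalized by $W(1)=1$. By [JS],
$$\mathcal Z(s,W,\overline W,1_{\mathfrak o^n})=\operatorname{vol}(K)\,L(s,\pi\times\tilde\pi).$$
At $s=1$ the left side is $\|W\|^2$. Hence
$$J_\pi(\varphi)=\frac{\operatorname{tr}\pi(\varphi)}{\operatorname{vol}(K)L(1,\pi\times\tilde\pi)},\qquad Z(\Phi,\chi,\pi)=\operatorname{tr}\pi(\varphi)\,\frac{L(\frac12,(\pi\otimes\chi)\times\tilde\pi)}{L(1,\pi\times\tilde\pi)}.\tag{4.10}$$
Expanding the numerator in a power series and applying Lemma 4.4.1, we find that $O_{n-1}\Phi=f_\varphi$.

Finally, $\hat\Phi=\Phi$, and $f_\varphi$ is even in $r$ and in $g$. So (4.3) gives $\mathcal H_{\rm Ad}f_\varphi=f_\varphi^\vee$. This completes the proof of Theorem 4.0.1. ∎

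### 4.6. The trace-zero summand

Let $\Gamma$ be the unitary convolution in $r$ with Mellin multiplier $\gamma(\frac12,\chi,\psi)$. Put $\mathcal H^\circ=\Gamma^{-1}\mathcal H_{\rm Ad}$. Equivalently, divide the multiplier in (3.2) by $\gamma(\frac12,\chi,\psi)$.

Let $\mathcal C$ be the ideal of those $\alpha\in\mathcal S(F^\times)$ for which $L(\frac12,\chi)M_\chi\alpha$ is entire. Put $\mathcal D^\circ=\mathcal C*\mathcal D^-$, which is a subspace of $\mathcal D^-$ by (4.4).

**4.6.1. Corollary.** *The operator $\mathcal H^\circ$ maps $\mathcal D^\circ$ isomorphically onto $(\mathcal D^\circ)^\vee$, and it acts on relative characters by the gamma factor of $\mathrm{Id}\otimes\mathfrak{sl}_n$. If $F$ is non-Archimedean, then $\mathcal D\subset\mathcal D^\circ$, and Theorem 4.0.1(3) holds for $\mathcal H^\circ$ with $\mathfrak{sl}_n$ in place of $\mathfrak{gl}_n$.*

*Proof.* Tate's functional equation gives $\Gamma^{-1}\mathcal C=\mathcal C^\vee$, and
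$$\mathcal H^\circ(\alpha*f)=(\Gamma^{-1}\alpha)*\mathcal H_{\rm Ad}f.$$
This proves the first sentence. For the fundamental lemma, take $\alpha$ to be $\mathfrak o^\times$-invariant, with $M_\chi\alpha=L(\frac12,\chi)^{-1}$ for unramified $\chi$.

It remains to prove the inclusion. Bernstein [Be] showed that a distribution on $G$ invariant under $P_1$-conjugation is invariant under $G$-conjugation. Hence every $G$-invariant generalized function on $\bar X$ is independent of $v$: Bernstein's theorem gives this on $v\ne0$, and the action of the centre excludes a term supported at $v=0$. By Fourier transform, every $G$-invariant functional on $\mathcal S(\bar X)$ factors through restriction to $v=0$.

The function $\Phi$ of Lemma 4.2.1 is therefore a finite sum of terms $h\Phi'-\Phi'$. By (4.4), the operator $h-1$ has Mellin multiplier $|\det h|^{-1/2}\chi(\det h)^{-1}-1$. This vanishes at the pole $\chi=|\cdot|^{-1/2}$ of $L(\frac12,\chi)$. ∎

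We do not prove that $\mathcal D\subset\mathcal D^\circ$ for Archimedean $F$.

All our operators preserve $\det g$. For $n=2$ and $\det g=1$, the three Fourier factors of $\mathcal H^\circ$ correspond to the three Fourier convolutions of [S2, §9].

## 5. Lifting from tori to $\mathrm{GL}_n$

### 5.1. Statement of the results

In this section $F$ has characteristic zero. Let $E/F$ be a cyclic field extension of degree $d$, and let $\eta$ be a character of $F^\times$ with kernel $\mathrm{Nm}\,E^\times$. Write $n=md$, and let $H=\mathrm{GL}_m(E)\subset G$. Put $\chi=\eta|\cdot|^{1/2}$. By (4.10), this corresponds to the $\eta$-twisted adjoint $L$-function at $s=1$.

Call $\gamma\in H$ *regular* if its characteristic polynomial $a(\gamma)$ over $F$ is separable. Let $I(\gamma,\varphi^H)$ be the orbital integral on $H$, multiplied by the square root $|D_H(\gamma)|^{1/2}$ of the Weyl discriminant. The centralizer $E_a^\times$ now carries the multiplicative measure derived from the self-dual measure for $\psi\circ\operatorname{tr}$. A *test function* on $H$ is an element of $C_c^\infty(H)$ if $F$ is $p$-adic, and a Harish-Chandra Schwartz function otherwise.

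**5.1.1. Theorem.** *There is a constant $c\ne0$, depending only on $\eta$, $m$ and $\psi$, for which the operator*
$$\mathcal T_Ef(\gamma)=c\,|{\det}_F\gamma|^{\frac{1-n}2}\,\big(\mathcal U_\chi^{-1}M_\chi f\big)(a(\gamma)),\qquad f\in\mathcal D^-,\tag{5.1}$$
*has the following properties.*

1. *There is a test function $f^H$ with $\mathcal T_Ef(\gamma)=I(\gamma,f^H)$ for all regular $\gamma$.*
2. *For every irreducible tempered representation $\sigma$ of $H$, with automorphic induction $\pi$, we have $\operatorname{tr}\sigma(f^H)=J_{\chi,\pi}(f)$.*
3. *Let $E/F$ and $\psi$ be unramified, and let $\varphi\mapsto\varphi'$ be the homomorphism of spherical Hecke algebras dual to automorphic induction. Then $\mathcal T_Ef_\varphi=I(\cdot,\varphi')$.*
4. *If $F$ is $p$-adic and $m=1$, the image of $\mathcal T_E$ is exactly $C_c^\infty(E^\times)^{\mathrm{Gal}(E/F)}$.*

The constant $c$ comes from the Whittaker normalization of the endoscopic character identity recalled in §5.2.

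For $n=2$, formula (5.1) is a single Fourier transform, as in [S2, §10]. For a cyclic cubic field, put $f_\chi(t_1,t_2,t_3)=M_\chi f(z_3(t_1,t_2,t_3))$. By §2.3, the last factor of (5.1), at $a=\lambda^3-x_2\lambda^2-x_3\lambda-t$, is the iterated Fourier integral
$$\int_{F^2}\!\int_Ff_\chi\Big(-\frac{\beta\xi t}{\alpha},\frac\alpha\beta,\frac1\xi\Big)\frac{\eta^{-1}(-\beta\xi)}{|\beta|^2|\xi|^3}\,\psi\Big(\frac{\alpha^2}\beta-\frac{t\beta^2+\xi}\alpha-\alpha x_2-\beta x_3\Big)d\xi\,d\alpha\,d\beta.$$

The operator $\mathcal T_E$ factors through $M_\chi\mathcal D^-$. This space contains $M_\chi\mathcal D=\mathcal K_G$, so $\mathcal T_E$ is also defined on $\mathcal K_G$.

**5.1.2. Theorem.** *Let $F$ be $p$-adic, and let $T=\prod E_i^\times$ be a maximal torus of $G$ such that each $E_i/F$ is a tower of cyclic extensions. There is an abelian operator $\mathcal T_T:\mathcal K_G\to C_c^\infty(T)$ such that*
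$$\int_T\mathcal T_Tf(\tau)\,\theta(\tau)\,d^\times\tau=J_{\pi(\theta)}(f)$$
*for every unitary character $\theta=\prod\theta_i$. Here $\pi(\theta)$ has Langlands parameter $\bigoplus\mathrm{Ind}_{E_i}^F\theta_i$.*

### 5.2. $\kappa$-orbital integrals

We recall the endoscopic results that we use. For regular $\gamma$, let $Q_1,\dots,Q_d$ be the Galois conjugates of its characteristic polynomial over $E$, in a fixed order. Put
$$R(\gamma)=e\prod_{i<j}\mathrm{Res}(Q_i,Q_j),$$
where the constant $e\in E^\times$ is chosen so that $R$ takes values in $F^\times$.

**(a)** Every $\varphi\in\mathcal S(G)$ has a transfer $\varphi^H$, which is a test function satisfying
$$I(\gamma,\varphi^H)=\eta(R(\gamma))\,|D_G(\gamma)|^{1/2}\int_{G_\gamma\backslash G}\varphi(h^{-1}\gamma h)\,\eta(\det h)\,dh.$$

**(b)** For $\sigma$ tempered, its automorphic induction $\pi$ is tempered and satisfies $\pi\simeq\pi\otimes\eta$. Moreover,
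$$\operatorname{tr}(A_\pi\pi(\varphi))=c_0\operatorname{tr}\sigma(\varphi^H),$$
with $c_0\neq0$ independent of $\sigma$.

For $p$-adic fields these are results of Waldspurger, Henniart–Herb [HH] and Henniart–Lemaire [HL]. See [HI], where the constant is determined in terms of $\varepsilon$-factors. For $\mathbb C/\mathbb R$ see [Sh] and [He]. In that case both sides of (b) are tempered distributions, so the identity extends from $C_c^\infty(G)$ to $\mathcal S(G)$.

*Proof of Theorem 5.1.1(1)–(3).* We first observe that the transfer factor is constant on companion matrices. Write $\gamma=h_\gamma^{-1}\gamma_ah_\gamma$ and $v=e_1h_\gamma$. Then $\det h_\gamma=\det_F(v,v\gamma,\dots,v\gamma^{n-1})$. Diagonalizing $\gamma$ over $\bar F$ and applying Vandermonde's formula, we get
$$\det h_\gamma=\text{const}\cdot R(\gamma)\cdot\mathrm{Nm}_{E/F}\,{\det}_E(v,v\gamma,\dots,v\gamma^{m-1}).$$
So $\eta(R(\gamma))\,\eta(\det h_\gamma)^{-1}$ is a constant $c_1$.

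Next we compare measures. The measure used on $E_a^\times$ in (3.1) is $|D(a)|^{-1/2}$ times the present one, and $|D_G(\gamma)|=|D(a)|\,|\det_F\gamma|^{1-n}$. The character $\eta\circ\mathrm{Nm}$ is trivial on $E_a^\times$, because $E_a\supset E$.

Let $f=O_{n-1}\Phi$. By (4.9) and Proposition 4.3.1,
$$I\big(\gamma,(\Phi^\flat)^H\big)=c_1\,|{\det}_F\gamma|^{\frac{1-n}2}\,\big(\mathcal U_\chi^{-1}M_\chi f\big)(a(\gamma)).$$
Here $\mathcal U_\chi^{-1}M_\chi f$ is taken to be continuous on the separable polynomials, as it may be by (3.1).

Put $c=c_0c_1$ and $f^H=c_0(\Phi^\flat)^H$. This proves (1), and (2) follows from (b) and (4.8).

For (3), the quotient of $L$-values in (4.10) equals $1$ when $\chi=\eta|\cdot|^{1/2}$ and $\pi\simeq\pi\otimes\eta$. Hence, for every tempered $\sigma$,
$$\operatorname{tr}\sigma(f_\varphi^H)=\operatorname{tr}\pi(\varphi)=\operatorname{tr}\sigma(\varphi').$$
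By [Ka], the two functions have the same orbital integrals. ∎

### 5.3. Transfer to tori

Let $F$ be $p$-adic. Let $\mathfrak z(G)$ be the space of regular functions on the Bernstein variety which are supported on finitely many components.

The scalar Whittaker Paley–Wiener theorem [BP, §2] says that the functions $\pi\mapsto J_\pi(\varphi)$, for $\varphi\in C_c^\infty(G)$, are exactly the elements of $\mathfrak z(G)$, evaluated at the cuspidal support of $\pi$. The normalization used there is by regularized integrals of matrix coefficients. By [LM, Lemma 4.4], it agrees with ours up to a constant depending only on measures. Together with Lemma 4.4.1, this gives an isomorphism
$$\mathcal K_G\simeq\mathfrak z(G).\tag{5.2}$$

*Proof of Theorem 5.1.1(4).* The function $\mathcal T_Ef$ is Galois invariant, since it depends only on $a(\gamma)$.

Let $\mathfrak X$ be the variety of characters of $E^\times$. By (2) and (5.2), it suffices to show that automorphic induction is a closed embedding of $\mathfrak X/\mathrm{Gal}(E/F)$ into the Bernstein variety.

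This map is injective, since $\mathrm{Ind}\,\theta$ determines the Galois orbit of $\theta$. It is finite-to-one on components. Each component of $\mathfrak X$ is a copy of $\mathbb C^\times$. The value of the central character at a uniformizer of $F$ pulls back to a nonconstant monomial on it, so the map from $\mathfrak X$ is finite and unramified. The stabilizer of a component acts on it by translations, so $\mathfrak X\to\mathfrak X/\mathrm{Gal}(E/F)$ is étale. The map from the quotient is thus finite, unramified and injective, hence a closed embedding. ∎

*Proof of Theorem 5.1.2.* Let
$$\mathcal R_G=|\det|^{\frac{1-n}2}\,\mathcal U^{-1}_{|\cdot|^{1/2}}$$
be the operator of Theorem 5.1.1 for $E=F$. Define it in the same way for products of general linear groups over extensions of $F$; for $\mathrm{GL}_1$ it is the identity.

Let $f\in\mathcal K_G$. Automorphic induction defines a morphism of Bernstein varieties which is finite-to-one on components. By (5.2) for $G$ and for $H$, there is an $f'\in\mathcal K_H$ with $J_\sigma(f')=J_\pi(f)$ for all tempered $\sigma$. The orbital integrals $\mathcal R_Hf'$ and $\mathcal T_Ef$ have the same tempered traces, so they are equal. Thus the abelian operator
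$$\mathcal R_H^{-1}\circ\mathcal T_E:\ \mathcal K_G\to\mathcal K_H$$
realizes automorphic induction on relative characters.

Now let $M$ be a Levi subgroup. The normalized orbital integrals of a function on $G$ restrict on $M$ to those of its constant term. The same argument therefore shows that
$$\mathcal R_M^{-1}\circ(\text{restriction to }M)\circ\mathcal R_G:\ \mathcal K_G\to\mathcal K_M$$
realizes parabolic induction.

Apply this with $M=\prod\mathrm{GL}_{[E_i:F]}$. Then, in each factor, apply the previous operator once for every step of the tower. The composition takes values in $\mathcal K_T=C_c^\infty(T)$ and has the required property. ∎

## 6. An application: Poisson summation

Now let $F$ be a global field, with adeles $\mathbb A$, and let $\psi$ be a nontrivial character of $\mathbb A/F$. Let $f=\prod f_v$, where $f_v\in\mathcal D_v^-$ and $f_v=f_{1_{K_v}}$ for almost all $v$. Put $\mathcal H_{\rm Ad}f=\prod\mathcal H_{\rm Ad}f_v$. We regard these as functions of $(r,t)\in\mathbb G_m^{n+1}$, through $g=z_n(t)$.

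**6.0.1. Theorem.** *Suppose that $f_{v_1}$ and $\mathcal H_{\rm Ad}f_{v_2}$ are smooth and compactly supported in $(r,t)$, for two distinct places $v_1,v_2$. Then*
$$\sum_{(r,t)\in(F^\times)^{n+1}}f(r,t)=\sum_{(r,t)\in(F^\times)^{n+1}}\mathcal H_{\rm Ad}f(r,t),$$
*and both sums converge absolutely.*

*Proof.* We apply Poisson summation for each Fourier factor of (1.2). We do so before integrating over $\mathrm{SL}_n$, so that the non-generic fibres need no separate treatment.

Write $f=O_{n-1}\Phi$, with $\Phi_v=1_{\mathfrak o_v^n\times K_v}$ for almost all $v$. By (4.3) and (4.6), we may take $\Phi_{v_1}$ and $\hat\Phi_{v_2}$ from Lemma 4.2.1, with $\Psi$ compactly supported in $G\times\Omega_n$. The bound (4.2) holds with constant $1$ at almost all places. Hence it and Lemma 4.1.1 hold over $\mathbb A$, with all norms replaced by products of local norms.

For $h\in\mathrm{SL}_n(\mathbb A)$, put
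$$\theta_k(h)=\sum_{\delta\in P_{k+1}(F)\backslash G(F)}\ \sum_{g\in G(F)/N_k(F)}\Phi_k(\delta h,g).$$
This converges absolutely by (4.2). Indeed, for large $M$, the sum $\sum_{g\in G(F)}\|h^{-1}gg'\|^{-M}$ is bounded uniformly in $g'\in G(\mathbb A)$; this controls the sum over $g$ together with the integral over $N_k(\mathbb A)$. The coset of $\delta$ is determined by the wedge products of its first $j$ rows, for $j\le k+1$. The norms of these rational vectors are polynomially bounded by $\|v\|$, which controls the sum over $\delta$.

Apply Poisson summation on $U_k(F)$ to $\theta_{k-1}$. The zero frequency vanishes by (4.5) at $v_1$. By (4.1), the other frequencies add up to $\theta_k$. Since also $\Phi(0,\cdot)=0$, we obtain
$$\sum_{x\in\bar X(F)}\Phi(xh)=\theta_0(h)=\dots=\theta_{n-1}(h).$$
Only the big cell contributes to $\theta_{n-1}$, by the support condition at $v_1$. Therefore
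$$\theta_{n-1}(h)=\sum_{t\in(F^\times)^n}\ \sum_{\delta\in G(F)}\Phi_{n-1}(\delta h,z_n(t)).$$
Integration gives
$$\int_{\mathrm{SL}_n(F)\backslash\mathrm{SL}_n(\mathbb A)}\ \sum_{x\in\bar X(F)}\Phi(xh)\,dh=\sum_{r,t}f(r,t).\tag{6.1}$$

To justify this step, note that $C$ is rational when $(\det h,t)$ is, so $\langle C^{-1}\rangle=\langle C\rangle$ by the product formula. Lemma 4.1.1, with $k=n$ and $M'=B$, then bounds $\Phi_{n-1}(h,z_n(t))$ by any negative power of $\|(h,t)\|$. This gives absolute convergence.

The same argument at $v_2$ proves (6.1) for $\hat\Phi$. Poisson summation on $V(F)$ gives
$$\sum_x\Phi(xh)=\sum_x\hat\Phi(xh^{-\mathsf t}),$$
so the two integrals are equal. Finally, $\mathfrak j$ permutes the rational points, and (4.3) concludes the proof. ∎

## References

- [Ba] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).
- [Be] J. Bernstein, *$P$-invariant distributions on $\mathrm{GL}(N)$ and the classification of unitary representations of $\mathrm{GL}(N)$*, in Lecture Notes in Math. 1041 (1984).
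- [BK] A. Braverman and D. Kazhdan, *$\gamma$-functions of representations and lifting*, Geom. Funct. Anal., special volume (2000).
- [BP] R. Beuzart-Plessis, *Multiplicities and Plancherel formula for the space of nondegenerate Hermitian matrices*, J. Number Theory 230 (2022); arXiv:2008.05036.
- [CHH] M. Cowling, U. Haagerup and R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).
- [DW] T. Deng and D. Wu, *A trace formula derivation of the functional equation for symmetric square $L$-functions*, arXiv:2606.15729.
- [Fl] Y. Flicker, *The adjoint representation $L$-function for $\mathrm{GL}(n)$*, Pacific J. Math. 154 (1992).
- [FLN] E. Frenkel, R. Langlands and B. C. Ngô, *Formule des traces et fonctorialité: le début d'un programme*, Ann. Sci. Math. Québec 34 (2010).
- [He] G. Henniart, *Induction automorphe pour $\mathrm{GL}(n,\mathbb C)$*, J. Funct. Anal. 258 (2010).
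- [HH] G. Henniart and R. Herb, *Automorphic induction for $\mathrm{GL}(n)$ (over local non-Archimedean fields)*, Duke Math. J. 78 (1995).
- [HI] K. Hiraga and A. Ichino, *On the Kottwitz–Shelstad normalization of transfer factors for automorphic induction for $\mathrm{GL}_n$*, Nagoya Math. J. 208 (2012).
- [HL] G. Henniart and B. Lemaire, *Formules de caractères pour l'induction automorphe*, J. Reine Angew. Math. 645 (2010).
- [J1] H. Jacquet, *Smooth transfer of Kloosterman integrals*, Duke Math. J. 120 (2003).
- [J2] H. Jacquet, *Archimedean Rankin–Selberg integrals*, Contemp. Math. 489 (2009).
- [JPSS] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. 105 (1983).
- [JS] H. Jacquet and J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).
- [JZ] H. Jacquet and D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. Amer. Math. Soc. 300 (1987).
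- [Ka] D. Kazhdan, *Cuspidal geometry of $p$-adic groups*, and *Representations of groups over close local fields*, J. Analyse Math. 47 (1986).
- [Le] B. Lemaire, *Intégrabilité locale des caractères-distributions de $\mathrm{GL}_N(F)$ où $F$ est un corps local non-archimédien de caractéristique quelconque*, Compositio Math. 100 (1996).
- [LM] E. Lapid and Z. Mao, *A conjecture on Whittaker–Fourier coefficients of cusp forms*, J. Number Theory 146 (2015).
- [LN] Z. Luo and B. C. Ngô, *Nonabelian Fourier kernels on $\mathrm{SL}_2$ and $\mathrm{GL}_2$*, arXiv:2409.14696.
- [S2] Y. Sakellaridis, *Transfer operators and Hankel transforms between relative trace formulas, II: Rankin–Selberg theory*, arXiv:1805.04640.
- [Sh] D. Shelstad, *On geometric transfer in real twisted endoscopy*, Ann. of Math. 176 (2012).
- [SV] Y. Sakellaridis and A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).
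- [SW] Y. Sakellaridis and C. Wan, work in progress, announced in the Fields Institute lecture *Comparison of the trace formula with the Kuznetsov formula of $\mathrm{GL}(n)$, and separation of the residual spectrum*.
- [V] A. Venkatesh, *"Beyond endoscopy" and special forms on $\mathrm{GL}(2)$*, J. Reine Angew. Math. 577 (2004).
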